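\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremcit}{Theorem}
\renewcommand{\thetheoremcit}{\Alph{theoremcit}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\n}{\mathrm n}

\begin{document}
\title[Prescribed number of nodal domains]{Solutions with a prescribed number of nodal domains to the Brezis--Nirenberg problem in convex domains}
\author{Claude}
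\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem
$$
\begin{cases}
-\Delta u=|u|^{2^*-2}u+\lambda u&\text{ in }\Omega,\\
u=0&\text{ on }\partial\Omega,
\end{cases}
$$
where $\Omega\subset\R^N$ is any smooth bounded convex domain, $N\ge5$ and $2^*=\frac{2N}{N-2}$. For each fixed $\lambda\in(0,\lambda_1)$ and every sufficiently large $m$ we find at least $2^{m/4}$ solutions with exactly $m$ nodal domains. No symmetry or nondegeneracy of $\Omega$ is assumed. For large $m$ this extends the radial theorem of Cerami, Solimini and Struwe from balls to convex domains, and to the dimensions $5$ and $6$, where the radial statement is false.
\end{abstract}

\maketitle

\section{Introduction}

Brezis and Nirenberg \cite{BN} discovered that a linear term restores existence in the critical Dirichlet problem
\begin{equation}\label{1}
\begin{cases}
-\Delta u=|u|^{2^*-2}u+\lambda u&\text{ in }\Omega,\\
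u=0&\text{ on }\partial\Omega.
\end{cases}
\end{equation}
Here $\Omega\subset\R^N$ is a smooth bounded domain with Dirichlet eigenvalues $\lambda_1<\lambda_2\le\dots$, and $2^*=\frac{2N}{N-2}$. They found a positive solution for all $\lambda\in(0,\lambda_1)$ when $N\ge4$. Our subject is the number of \emph{nodal domains} of the other solutions, that is, the number of components of $\{u\ne0\}$. For radial solutions the following is classical.

\begin{theoremcit}[\cite{CSS,ABP,BN}]\label{thA}
Let $\Omega$ be a ball. If $N\ge7$ and $\lambda\in(0,\lambda_1)$, then for every $m\ge1$ problem \eqref{1} has a radial solution with exactly $m$ nodal domains. If $3\le N\le6$ and $\lambda>0$ is small, no radial solution changes sign.
\end{theoremcit}

In the low dimensions the radial branches blow up at positive values of $\lambda$. A precise description of this is given by Amadori, Gladiali, Grossi, Pistoia and Vaira \cite{AGGPV}. In rotationally symmetric domains, further solutions come from odd reflection of positive solutions in sectors \cite{FJ}.

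Without symmetry, there is a solution with two nodal domains if $N\ge6$ and $\lambda\in(0,\lambda_1)$, see \cite{CSS}. The main multiplicity result is this.

\begin{theoremcit}[\cite{DS,SZ}]\label{thB}
If $N\ge7$ and $\lambda>0$, problem \eqref{1} has infinitely many sign-changing solutions.
\end{theoremcit}

The minimax proof of Theorem \ref{thB} does not tell whether any of these solutions has more than two nodal domains. More detailed shapes, such as towers of bubbles \cite{IV,Pr}, rings \cite{PRV} and nodal profiles \cite{NPW}, have been obtained by fixing a configuration and letting $\lambda\to0$. The range of $\lambda$ then depends on the configuration. Two questions remain.

\medskip
\emph{Question 1. For a given $\lambda$ and a domain without symmetry, can one prescribe the number of nodal domains?}

\medskip
\emph{Question 2. Is the restriction $N\ge7$ in Theorem \ref{thA} due to the equation, or to radial symmetry?}

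\medskip
Our main result addresses both.

\begin{theorem}\label{main1}
Let $N\ge5$, let $\Omega\subset\R^N$ be smooth, bounded and convex, and let $\lambda\in(0,\lambda_1)$. There is $m_0$ such that, for every $m\ge m_0$, problem \eqref{1} has at least $2^{m/4}$ solutions with exactly $m$ nodal domains.
\end{theorem}

To our knowledge, in this generality it was not known that the number of nodal domains is unbounded.

Convexity is only used to provide a suitable segment. Call a pair $(A,B)$ of distinct boundary points a \emph{chord} if the open segment between them lies in $\Omega$. Our assumption is the following.

\medskip
\noindent\textbf{(C)} \emph{There is a nonempty compact set $\mathcal D$ of chords of a common length $L$, and a neighbourhood of $\mathcal D$ in $\partial\Omega\times\partial\Omega$ in which, outside $\mathcal D$, either always $|A-B|<L$ or always $|A-B|>L$.}

\medskip
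A convex domain satisfies (C), with $\mathcal D$ the set of its diameters. So does a domain with disconnected boundary, with $\mathcal D$ the set of shortest segments joining different components of $\partial\Omega$. Thus Theorem \ref{main1} is the case $\iota=0$ of the next statement.

\begin{theorem}\label{main2}
Let $N\ge5$ and let $\Omega$ satisfy \emph{(C)}. Suppose that $\lambda>0$ is not an eigenvalue, and let $\iota$ be the number of eigenvalues below $\lambda$, counted with multiplicity. For every large $m$, problem \eqref{1} has at least $2^{m/4}$ solutions whose number of nodal domains lies in $[m,m+\iota]$. They satisfy $C^{-1}m\le\int_\Omega|u|^{2^*}\le Cm$.
\end{theorem}

\begin{remark}
In particular, the number of solutions with energy at most $E$ grows at least exponentially with $E$. We do not treat small values of $m$, the dimensions $3$ and $4$, eigenvalues $\lambda$, or domains which violate \emph{(C)}.
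\end{remark}

Our solutions are chains of $k\sim m$ bubbles of alternating sign, placed along a chord which is almost orthogonal to $\partial\Omega$. Neighbouring bubbles repel each other, the boundary holds the two ends, and the term $\lambda u$ determines the size of the bubbles. There are two difficulties.

The first is that the reduced problem has of the order of $k$ variables and no symmetry. We write its gradient as an exact difference of fluxes, so that errors do not accumulate along the chain. We then show that, in terms of the sizes and of the vectors joining neighbours, the linearized infinite chain is invertible in $\ell^\infty$.

The second is the nodal count. The fields of equal bubbles of alternating sign cancel away from the chain, and the nodal set is then decided by error terms. We therefore replace some of the negative bubbles by the sign-changing crown solutions of \cite{dPMPP}. In equilibrium a crown carries a smaller charge than a standard bubble. The chain thus acquires a positive net charge, which isolates every negative region. The freedom in placing the crowns gives the exponential multiplicity.

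Several ingredients have earlier sources. Taking the number of bubbles as the large parameter, with weighted supremum norms, follows Wei and Yan \cite{WY}. Spikes on a segment orthogonal to the boundary were built by Ao, Musso and Wei \cite{AMW} for a singularly perturbed Neumann problem. Finitely many aligned bubbles in symmetric domains appear in \cite{BDP}. Crowns were used for \eqref{1} in the three-dimensional ball by Sun, Wei and Yang \cite{SWY}. Our invariant $\kappa$ is a power of the profile function of Neves, Pistoia and Wang \cite{NPW}. They use its sublevel sets in a retraction argument for one bubble as $\lambda\to0$, and we treat the conformal parameters in the same way.

Section \ref{s2} recalls the facts on crowns and prepares the building blocks. Section \ref{s3} studies infinite chains of charges. The reduction is carried out in Section \ref{s4}, and Theorem \ref{main2} is proved in Section \ref{s5}.

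\section{Known facts and the building blocks}\label{s2}

Throughout, $N\ge5$ and
$$
a=\tfrac{N-2}2,\quad p=1+\tfrac2a,\quad f(u)=|u|^{p-1}u,\quad \Gamma(x)=|x|^{-2a},\quad C_N=2a|\Sp^{N-1}| .
$$
For a solution of
\begin{equation}\label{yam}
-\Delta V=f(V),\qquad V\in D^{1,2}(\R^N),
\end{equation}
we put $V_{\delta,\xi}=\delta^{-a}V((\cdot-\xi)/\delta)$, and we let $\cK(V)$ be the kernel of $-\Delta-f'(V)$ in $D^{1,2}$. The solution is \emph{nondegenerate} if $\cK(V)$ is the tangent space to its orbit under the M\"obius group. The standard bubble $U=[N(N-2)]^{a/2}(1+|x|^2)^{-a}$ is nondegenerate \cite{Rey}.

By stereographic projection and elliptic regularity, $V/U$ is a $C^3$ function on $\Sp^N$, and $Z/U$ is $C^2$ for $Z\in\cK(V)$. Hence
$$
V=c(V)\Gamma+O(|x|^{1-N}),\qquad Z=c(Z)\Gamma+O(|x|^{1-N}),\qquad \int f(V)=C_Nc(V),
$$
and the expansions can be differentiated. If $c(V)>0$ we set
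$$
\kappa(V)=c(V)^{-2/a}\int_{\R^N}V^2,\qquad \kappa_0=\kappa(U).
$$

In the next statement, the existence, the symmetries and the estimate come from the construction of del Pino, Musso, Pacard and Pistoia \cite{dPMPP}. There the remainder is a sum of one term $o(1)U$ and of $n$ terms $o(1)U_{\mu_n,P_j}$. The nondegeneracy is due to Musso and Wei \cite{MW}.

\begin{theorem}\label{crown}
For $n$ in an unbounded set of integers, \eqref{yam} has a nondegenerate solution $Q_n$ such that, uniformly in $\R^N$ as $n\to\infty$,
\begin{equation}\label{cr}
Q_n=(1+o(1))U-(1+o(1))\sum_{j=1}^nU_{\mu_n,P_j}.
\end{equation}
Here $n^2\mu_n$ has a positive limit and $P_j=\sqrt{1-\mu_n^2}\,(\cos\frac{2\pi j}n,\sin\frac{2\pi j}n,0,\dots,0)$. Moreover $Q_n$ is even in $x_3,\dots,x_N$, and is invariant under the Kelvin transform and under the rotation by $2\pi/n$ in the $(x_1,x_2)$ plane.
\end{theorem}

Let $d_n$ be the distance on $\Sp^N$ to the points $P_j$. Summing the bubbles gives
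\begin{equation}\label{sumcr}
U^{-1}\sum_jU_{\mu_n,P_j}\le Cn^{2-N}(n^{-2}+d_n)^{2-N}(1+nd_n).
\end{equation}

\begin{lemma}\label{two}
For large $n$, the function $Q_n$ has exactly two nodal domains.
\end{lemma}

\begin{proof}
By the Sobolev inequality, the integral of $|Q_n|^{2^*}$ over a nodal domain is at least $\int U^{2^*}$. Since $Q_n\le(1+o(1))U$, there is only one positive domain.

By \eqref{cr}, up to a rotation $Q_n(P_j+2\pi x/n)$ converges in $C^1_{\rm loc}$, away from the poles, to
$$
c_1-c_2\sum_{i\in\Z}\Gamma(x-ie),\qquad c_1,c_2>0,\quad |e|=1.
$$
The Pohozaev identity on a small ball about the origin passes to the limit. It shows that the regular part of this function vanishes at $0$, that is, $c_1=2c_2\sum_{i\ge1}i^{-2a}<3c_2$. On the line $\R e$ we have $\sum_i\Gamma(x-ie)\ge2^{2a}\ge8$. So a single negative domain contains the circle through the $P_j$, together with the balls $B(P_j,c/n)$ for a small $c>0$. Any other negative domain would lie in $\{c'/n\le d_n\le C/n\}$, where the integral of $|Q_n|^{2^*}$ tends to zero.
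\end{proof}

We need crowns for which $\kappa$ is slightly larger than $\kappa_0$.

\begin{proposition}\label{block}
There are arbitrarily small $\eta>0$ for which one can find a compact manifold with boundary $\Theta$, and a family $(V_\theta)_{\theta\in\Theta}$ of conformal images of one $Q_n$, such that:
\begin{enumerate}[(i)]
\item $c(V_\theta)>0$, and $V_\theta$ has exactly two nodal domains;
\item the differential of $(\delta,\xi,\theta)\mapsto(V_\theta)_{\delta,\xi}$ at $(1,0,\theta)$ is an isomorphism onto $\cK(V_\theta)$;
\item $\hat\eta(\theta)=\kappa(V_\theta)/\kappa_0-1$ is smooth, takes values in $[\eta,2\eta]$, and its gradient points strictly outwards on $\partial\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $v=Q_n/U$ as a function on $\Sp^N$. For $O\in SO(N+1)$ let $V_O=U\cdot(v\circ O)$, and let $\zeta$ be the image under $O$ of the point at infinity. If $v(\zeta)>0$, a change of variables gives
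\begin{equation}\label{kap}
\frac{\kappa(V_O)}{\kappa_0}=v(\zeta)^{-2/a}\int_{\Sp^N}v^2\varrho(t)\,dy,\qquad t=y\cdot\zeta,\quad \varrho(t)=c\,(1-t)^{-2},
\end{equation}
where $\int\varrho=1$. Under $\varrho\,dy$ the variable $t$ has density proportional to $(1-t)^{a-2}(1+t)^a$. Therefore $\int t\varrho=1/a$.

\emph{Step 1: expansion of \eqref{kap}.} The function $\psi=v-1$ satisfies
$$
(\Delta+N)\psi=R:=-a(a+1)\big(f(1+\psi)-1-p\psi\big).
$$
By its symmetries it is orthogonal to the kernel of $\Delta+N$. Put $\alpha_n=\int|R|>0$ and $\beta_n=\int\psi^2$. Both tend to zero by \eqref{cr} and \eqref{sumcr}.

Fix $1<s<\frac N{N-2}$. Elliptic estimates bound $\psi/\alpha_n$ in $L^s$. So for a large fixed $T$,
$$
\int_{\{|\psi|\le T\}}(\psi^2+|R|)\le C\int|\psi|^s=o(\alpha_n).
$$
On the set $\{|\psi|>T\}$ we have $\psi<0$ and $R>0$, and this set shrinks to a great circle $\Sigma$. Let $\nu$ be the uniform probability measure on $\Sigma$. Rotation invariance gives $R/\alpha_n\rightharpoonup\nu$.

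Away from $\Sigma$ we have $|R|=o(1)|\psi|$. It follows that $\psi/\alpha_n$ converges, in $L^1$ and locally uniformly off $\Sigma$, to the even solution $\psi_\infty$ of $(\Delta+N)\psi_\infty=\nu$. Hence, locally uniformly for $\zeta\notin\Sigma$,
\begin{equation}\label{kexp}
\frac{\kappa(V_O)}{\kappa_0}-1=\alpha_n\Psi_1(\zeta)+\beta_n\Psi_2(\zeta)+o(\alpha_n+\beta_n),
\end{equation}
where $\Psi_1=2\int\psi_\infty\varrho-\frac2a\psi_\infty(\zeta)$ and $\Psi_2=\int\varrho\,d\nu$.

\emph{Step 2: $\Psi_1$ and $\Psi_2$ are positive and tend to $+\infty$ at $\Sigma$.} This is clear for $\Psi_2$. By duality $\Psi_1=\int\Phi(y\cdot\zeta)\,d\nu(y)$, where $\Phi(t)$ is the even solution of
$$
(\Delta+N)\Phi=\varrho(t)+\varrho(-t)-\tfrac1a(\delta_\zeta+\delta_{-\zeta}).
$$
Near $\pm\zeta$, the function $\Phi$ is asymptotic to a positive multiple of the distance to the power $2-N$. It remains to prove $\Phi>0$. Testing the equation with $t$ on the hemisphere $\{t>0\}$, we get
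$$
|\Sp^{N-1}|\,\Phi(0)=\int|t|\varrho-\frac1a=2\int_{\{t<0\}}|t|\varrho .
$$
Now $\varrho$ is increasing and convex, and $\int_{\{t<0\}}|t|=|\Sp^{N-1}|/N$. Thus
$$
0<N\Phi(0)<2\varrho(0)\le\varrho(t)+\varrho(-t).
$$
So $\varphi=\Phi-\Phi(0)$ satisfies $\varphi(0)=\varphi'(0)=0$ and
$$
\big((1-t^2)^{a+1}(t\varphi'-\varphi)\big)'=(1-t^2)^a\,t\,(\Delta+N)\varphi>0\qquad(0<t<1).
$$
Then $\varphi/t$ increases from $0$, and $\Phi\ge\Phi(0)>0$.

\emph{Step 3: conclusion.} By \eqref{kexp} and Step 2, there is a fixed compact region $\mathcal R\subset\Sp^N\setminus\Sigma$ with the following property for large $n$. The minimum $\eta$ of $\kappa/\kappa_0-1$ over $\zeta\in\mathcal R$ is positive, tends to zero with $1/n$, and is smaller than the minimum over $\partial\mathcal R$. Since $v$ is smooth where it is positive, \eqref{kap} is smooth in $\zeta\in\mathcal R$. Choose a regular value $\eta'\in(\eta,2\eta)$ below the boundary minimum.

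Let $H$ be the stabilizer of $v$ in $SO(N+1)$. Let $\Theta\subset H\backslash SO(N+1)$ consist of the classes of those $O$ with $\zeta\in\mathcal R$ and $\kappa/\kappa_0-1\le\eta'$. Then (iii) holds, and (i) follows from Lemma \ref{two}.

The stabilizer of $v$ in the full M\"obius group preserves the measure $|v|^{2^*}dy$, so it is compact and fixes a point of the hyperbolic ball. The symmetries in Theorem \ref{crown} fix only the centre. Hence this stabilizer lies in $O(N+1)$. Every orientation preserving M\"obius map is, uniquely and smoothly, a map $x\mapsto(x-\xi)/\delta$ followed by a rotation of $\Sp^N$. So $(\delta,\xi,\theta)$ are coordinates on the orbit, and (ii) follows from nondegeneracy.
\end{proof}

\section{Infinite chains of charges}\label{s3}

A \emph{chain} is a sequence $(\xi_i,q_i,\eta_i)_{i\in\Z}$ in $\R^N\times(0,\infty)\times\R$. Given a unit vector $e$, we write
$$
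\sigma_i=(-1)^{i+1},\qquad w_i=\log q_i,\qquad b_i=\xi_{i+1}-\xi_i=(1+l_i)e+t_i,\quad t_i\perp e .
$$
The chain is \emph{$r$-regular} if $|w_i|,|l_i|,|t_i|,|\eta_i|\le r$ for all $i$. We always assume that $r$ is small in terms of $N$. We shall use
\begin{equation}\label{S}
S:=\sum_{n\ge1}(-1)^{n+1}n^{-2a}\ge\frac78,\qquad \sum_{n\ge2}n^{-2a}<0.21 .
\end{equation}
To a chain we attach the potential $h=\sum_i\sigma_iq_i\Gamma(\cdot-\xi_i)$, the interactions $E_{ij}=-\sigma_i\sigma_jq_iq_j\Gamma(\xi_i-\xi_j)$, and
\begin{equation}\label{gT}
g_i=\sum_{j\ne i}E_{ij}-2S(1+\eta_i)q_i^{2/a},\qquad
T_i=-2a\sum_{j\le i<j'}E_{jj'}\frac{\xi_{j'}-\xi_j}{|\xi_{j'}-\xi_j|^2}.
\end{equation}
These are the derivatives, in $w_i$ and in $b_i$, of the formal energy
$$
\sum_{i<j}E_{ij}-aS\sum_i(1+\eta_i)q_i^{2/a}.
$$

Let $\cS_0=\nabla h\otimes\nabla h-\frac12|\nabla h|^2\,\mathrm{Id}$. Let $\Pi_i$ be the hyperplane orthogonal to $e$ through $\frac12(\xi_i+\xi_{i+1})$. Then, with $\n$ the outer normal,
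\begin{equation}\label{flux0}
\int_{\partial B(\xi_i,1/4)}\cS_0\,\n=C_N(T_{i-1}-T_i),\qquad \int_{\Pi_i}\cS_0\,e=-C_NT_i .
\end{equation}
Indeed $\cS_0$ is divergence free off the poles. Its flux around $\xi_i$ is $-C_N\sigma_iq_i$ times the gradient at $\xi_i$ of the potential of the other charges. This gives both formulas for finitely many charges, and dominated convergence gives the general case.

\begin{lemma}\label{lin}
For an $r$-regular chain, with errors measured in $\ell^\infty$,
\begin{align*}
(g,\;T\cdot e+2aS)&=\cH(w,l)-(2S\eta_i,0)_{i}+O(r^2),\\
T-(T\cdot e)e&=-2a(t+\mathcal Et)+O(r^2).
\end{align*}
Here $\|\mathcal E\|_{\ell^\infty\to\ell^\infty}\le\frac14$, and $\cH$ is a symmetric convolution operator with kernel $O(|n|^{-2a})$. Its $2\times2$ symbol $\hat\cH$ is of class $C^1$ and invertible at every frequency. Moreover
\begin{equation}\label{sym}
\hat\cH_{11}(0)>0,\qquad \hat\cH_{11}(\pi)<0,\qquad \hat\cH_{12}(\pi)=0 .
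\end{equation}
\end{lemma}

\begin{proof}
Exactly $n$ pairs $j\le i<j'$ have $j'-j=n$. So the series \eqref{gT} and their derivatives in the $\ell^\infty$ variables are dominated by $C\sum n^{-2a}$, and we can expand term by term. This gives the decay of the kernel, and $\|\mathcal E\|\le\sum_{n\ge2}n^{-2a}$. The symbol is $C^1$ because $2a\ge3$. The first component of $\cH(w,l)$ is
$$
\sum_{n\ge1}\frac{(-1)^{n+1}}{n^{2a}}\Big(2w_i+w_{i+n}+w_{i-n}-\frac{2a}n\sum_{j=i-n}^{i+n-1}l_j\Big)-\frac{4S}aw_i ,
$$
which yields \eqref{sym}, since $a>1$.

Put $X_{j,n}=w_j+w_{j+n}$ and $L_{j,n}=\frac1n(l_j+\dots+l_{j+n-1})$. The quadratic form of $\cH$ on $\ell^2$ is
$$
\sum_{n\ge1}\frac{(-1)^{n+1}}{n^{2a}}\sum_j\Big[(X_{j,n}-2aL_{j,n})^2+2aL_{j,n}^2\Big]-\frac{4S}a\|w\|_2^2 .
$$
For $w=0$ it is at least $c\|l\|_2^2$, by \eqref{S}.

Next take $l_j=(w_j+w_{j+1})/(2a+1)$ with $\|w\|_2=1$. The inner sum is at most $\frac4{2a+1}$ for $n=1$, and at most $16$ for every $n$. Even values of $n$ contribute negatively, and the sum of $n^{-2a}$ over odd $n\ge3$ is at most $\frac32\,9^{-a}$. So the form is at most
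$$
\frac4{2a+1}+24\cdot9^{-a}-\frac7{2a}<0,
$$
because $16a<9^a$ for $a\ge\frac32$. Both test subspaces are translation invariant. Hence the Hermitian matrix $\hat\cH$ has one positive and one negative eigenvalue at each frequency.
\end{proof}

\begin{lemma}\label{straight}
If an $r$-regular chain has $T_i=\mathbf T$ for all $i$, then every $b_i$ is parallel to $\mathbf T$.
\end{lemma}

\begin{proof}
We have $\mathbf T=-2aSe+O(r)\ne0$. Let $b_i'$ be the component of $b_i$ orthogonal to $\mathbf T$. Project the formula for $T_i$ on $\mathbf T^\perp$ and isolate the pair $(i,i+1)$. By \eqref{S} this gives $|b_i'|\le\frac12\sup_j|b_j'|$ for all $i$.
\end{proof}

The next lemma will control the nodal set. We write $x=se+y$ with $y\perp e$ and $\rho=|y|$.

\begin{lemma}\label{pos}
For every $M$ and every sufficiently small $\eta>0$ there is $R\geq1$ with the following property. Consider an $M\eta$-regular chain with $\xi_i=s_ie$ and $g_i=0$ for all $i$, and the condition
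\begin{equation}\label{pat}
\eta_i=0\ \text{ for odd }i,\qquad \eta_i\ge0\ \text{ and }\ \max(\eta_i,\eta_{i+2})\ge\eta\ \text{ for even }i .
\end{equation}
\begin{enumerate}[(a)]
\item If \eqref{pat} holds for all $i\in\Z$, then $h>0$ on $\{\rho=R\}$ and on $\{s=s_j\}$ for all odd $j$.
\item If \eqref{pat} holds for $i\ge1$ and $(s_{1-i},q_{1-i},\eta_{1-i})=(-s_i,q_i,\eta_i)$, the same is true within $\{s>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Constants may depend on $M$, but not on $\eta$. Let $\rho\ge1$ and $\gamma(t)=(t^2+\rho^2)^{-a}$. Put $\varphi(t)=2\gamma(s-t)$ in case (a), and $\varphi(t)=\gamma(s-t)-\gamma(s+t)$ in case (b). With $\varphi_i=\varphi(s_i)$, in both cases
$$
2h=\sum_{i\in\Z}\sigma_i(q_i-1)\varphi_i+P,\qquad P=\sum_{i\in\Z}\sigma_i\varphi_i .
$$
The number $\Lambda=\int_\R|\varphi|$ is comparable to $\rho^{1-2a}$ in case (a), and to $\rho^{1-2a}\min(1,s/\rho)$ in case (b). Also $\int|\varphi'|\le C\Lambda/\rho$. Consequently
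$$
\sum|\varphi_i|\le C\Lambda,\qquad \sum|\varphi_{i+1}-\varphi_i|\le C\Lambda/\rho .
$$
By \eqref{pat}, for large $\rho$ we have $-\sum\sigma_i\eta_i\varphi_i=\sum\eta_i|\varphi_i|\ge c\eta\Lambda$.

Multiply the equation $g_i=0$ by $\sigma_i\varphi_i$ and sum. The kernel of $\cH$ has a finite first moment and $\hat\cH_{12}(\pi)=0$. So Lemma \ref{lin} gives
$$
\hat\cH_{11}(\pi)\sum\sigma_iw_i\varphi_i=2S\sum\sigma_i\eta_i\varphi_i+O\big(\eta\Lambda/\rho+\eta^2\Lambda\big).
$$
Since $\hat\cH_{11}(\pi)<0$, there is $\rho_0$ such that for small $\eta$
\begin{equation}\label{net}
\sum\sigma_i(q_i-1)\varphi_i\ge c\eta\Lambda\qquad\text{if }\rho\ge\rho_0 .
\end{equation}
An alternating sum is bounded by the total variation of its terms, so $|P|\le C\Lambda/\rho$. Thus $h>0$ on $\{\rho=R\}$ when $R$ is a large multiple of $1/\eta$.

Now let $s=s_j$ with $j$ odd. Write $s_i=i-\frac12+y_i$, so that $|y_{i+1}-y_i|\le M\eta$. For $\tau\in[0,1]$ put
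$$
s_i^\tau=i-\tfrac12+\tau y_i,\qquad P(\tau)=2\sum_i\sigma_i\gamma(s_j^\tau-s_i^\tau).
$$
Then $P(1)=P$. The potential of the unperturbed chain vanishes on the hyperplanes $s\in\Z$ and as $\rho\to\infty$. By the maximum principle it is positive in the slab $j-1<s<j$. Hence $P(0)>0$ for every $\rho>0$. Estimating by the total variation again,
$$
|P'(\tau)|=2\Big|\sum_i\sigma_i(y_j-y_i)\gamma'(s_j^\tau-s_i^\tau)\Big|\le C\eta\int\big(|\gamma'|+(\rho+|t|)|\gamma''|\big)dt\le C\eta\rho^{-2a}.
$$
In case (b) with $s_j\le\rho$ we need a better bound. Here $y_{1-i}=-y_i$ and $|y_i|\le C\eta|s_i|$. Pairing $i$ with $1-i$ gives
$$
P'(\tau)=y_j\sum_i\sigma_i\big[\gamma'(s_j^\tau-s_i^\tau)-\gamma'(s_j^\tau+s_i^\tau)\big]-\int_{-s_j^\tau}^{s_j^\tau}\sum_i\sigma_iy_i\gamma''(s_i^\tau+t)\,dt ,
$$
which is $O(\eta s_j\rho^{-2a-1})$ by the same argument.

In all cases, therefore, $P\ge-C\eta\Lambda/\rho$. After increasing $\rho_0$ independently of $\eta$, \eqref{net} shows that $h>0$ on $\{s=s_j,\ \rho\ge\rho_0\}$. For $\rho\le\rho_0$, the function $h$ equals the positive unperturbed potential $\frac12P(0)$ up to $O(\eta)(1+\rho^{-2a})$. So it is positive there too if $\eta$ is small.
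\end{proof}

\section{The finite dimensional reduction}\label{s4}

\subsection{The configurations and the ansatz}

After a dilation we may assume $L=1$ in (C). Fix $\eta$ and $\Theta$ as in Proposition \ref{block}. Let $k$ be a large odd integer. Let $I\subset\{2,4,\dots,k-1\}$ be a set which contains all the indices congruent to $2$ modulo $4$. Problem \eqref{1} is equivalent to
\begin{equation}\label{resc}
-\Delta u-\mu u=f(u)\ \text{ in }\Omega_k=k\Omega,\qquad u=0\ \text{ on }\partial\Omega_k,\qquad \mu=\lambda/k^2 .
\end{equation}
Its energy is $J(u)=\int\frac12|\nabla u|^2-\frac\mu2u^2-\frac1{p+1}|u|^{p+1}$. Define $\e=\e_k\to0$ by
\begin{equation}\label{eps}
\mu\kappa_0\e^2=2aSC_N\e^{2a}.
\end{equation}
Let $G$ be the Dirichlet inverse of $-\Delta-\mu$ in $\Omega_k$. Since $\lambda$ is not an eigenvalue, scaling gives $|G[\psi]|\le C\,\Gamma*|\psi|$ with $C$ independent of $k$.

For $(A,B)$ near $\mathcal D$ put $e=(B-A)/|B-A|$. The chords of $\mathcal D$ are orthogonal to $\partial\Omega$. So there is $\beta>0$ such that, for all $(A,B)$ near $\mathcal D$, the double cone
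\begin{equation}\label{cone}
\{kA+se+y:\ y\perp e,\ |y|<2\beta s^*\},\qquad s^*=\min(s,\,k|A-B|-s),
\end{equation}
lies in $\Omega_k$. Using Sard's theorem, choose a compact neighbourhood $\cA$ of $\mathcal D$ whose boundary lies in a regular level set of $|A-B|$. Take it so small that, with $\n$ the outer normal of $\Omega$,
\begin{equation}\label{base}
\big||A-B|-1\big|+|\n(A)+e|+|\n(B)-e|\le\eta\qquad\text{on }\cA .
\end{equation}

A \emph{configuration} consists of $(A,B)\in\cA$, parameters $\theta_i\in\Theta$ for $i\in I$, numbers $w_1,\dots,w_k$ and $l_0,\dots,l_k$, and vectors $t_1,\dots,t_{k-1}\perp e$, subject to
$$
\tfrac12l_0+l_1+\dots+l_{k-1}+\tfrac12l_k=0,\qquad \sum t_i=0,\qquad |w_i|,|l_i|,|t_i|<r_0 .
$$
Here $r_0$ is small in terms of $N$ and $\beta$, and we assume $\eta\le r_0$. With $t_0=t_k=0$, define
$$
b_i=(|A-B|+l_i)e+t_i,\qquad \xi_1=kA+\tfrac12b_0,\qquad \xi_{i+1}=\xi_i+b_i .
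$$
Then $\xi_k=kB-\frac12b_k$. The points $kA$ and $kB$ are transversal intersections of the line through $\xi_1,\xi_k$ with $\partial\Omega_k$. So $(A,B,l,t)\mapsto(\xi_1,\dots,\xi_k)$ is a local diffeomorphism. The balls $B_i=B(\xi_i,\frac14)$ are disjoint and contained in $\Omega_k$.

For $i\in I$ put $\eta_i=\hat\eta(\theta_i)$. For $i\notin I$ put $\eta_i=0$ and read $V_{\theta_i}$ as $U$. Let
$$
q_i=\exp w_i,\qquad \delta_i=\e\,\big(q_i/c(V_{\theta_i})\big)^{1/a},\qquad V_i=(V_{\theta_i})_{\delta_i,\xi_i}.
$$
Thus
\begin{equation}\label{Vi}
c(V_i)=\e^aq_i,\qquad \int V_i^2=\e^2\kappa_0(1+\eta_i)q_i^{2/a}.
\end{equation}
In this section the constants, and the terms $o(1)$ as $k\to\infty$, may depend on $\eta$ and $\Theta$. They are uniform in $I$ and in the configuration.

With $d(x)=\min_i|x-\xi_i|$, introduce the weights
$$
\cW=\frac{\e^a(1+d)}{(\e+d)^{N-2}},\qquad \omega=\frac{\e^a(1+d)^{4-N}}{\e+d},\qquad \varpi=\frac{\e(1+d)}{\e+d},\qquad \cM=\frac{\e^{a+1}(1+d)^{p+2-N}}{(\e+d)^4},
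$$
and the norm $\|\phi\|_*=\sup_{\Omega_k}|\phi|/\omega$. Note that
\begin{equation}\label{wts}
\omega\le\cW,\qquad \varpi\le1,\qquad \cW^{p-1}\omega=\varpi\cM .
\end{equation}

\begin{lemma}\label{conv}
In $\Omega_k$ we have $\Gamma*(\cM1_{\Omega_k})\le C\varpi\omega$.
\end{lemma}

\begin{proof}
We have $|\xi_i-\xi_j|\asymp|i-j|$ and $d\le Ck$. So $\sum_i(1+|x-\xi_i|)^{-b}\asymp(1+d)^{1-b}$ for every $b>1$. Therefore
$$
\cM\le C\e^{a+1}\sum_i(\e+|x-\xi_i|)^{-4}(1+|x-\xi_i|)^{p+1-N}.
$$
Each summand is integrable, since $p<3$ and $N\ge5$. Its convolution with $\Gamma$ is at most $C(\e+|x-\xi_i|)^{-2}(1+|x-\xi_i|)^{4-N}$. The sum of these terms is at most $C(\e+d)^{-2}(1+d)^{5-N}$, as required.
\end{proof}

Let $W_0=\sum_i\sigma_iG[f(V_i)]$. We have $|G[f(V_i)]|\le C\e^a(\e+|x-\xi_i|)^{2-N}$, hence $|W_0|\le C\cW$. The difference $G[f(V_i)]-V_i$ is $O(\e^a)$ on $\partial\Omega_k$, and its Laplacian is $-\mu G[f(V_i)]$. So it is $O(\e^a+\mu\e^{a+4-N})=O(\e^a)$ in $\Omega_k$. It follows that $|W_0-\sigma_iV_i|\le C\e^a$ in $B_i$.

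Using cut-off functions, change $W_0$ inside the balls $B(\xi_i,2\delta_i)$ into a function $W$ which equals $\sigma_iV_i$ on $B(\xi_i,\delta_i)$. Then $\|W-W_0\|_*\le C\e$. The quantity $|f(W)-\sum\sigma_if(V_i)|$ is at most $C\e^a\cW^{p-1}$ in the balls $B_i$, and at most $C\cW^p$ elsewhere. In both regions this is $O(\e\cM)$. By Lemma \ref{conv},
\begin{equation}\label{err}
\|G[f(W)]-W\|_*\le C\e .
\end{equation}

\subsection{The remainder term}

Fix $0\le\chi\in C_c^\infty(B(0,1))$, $\chi\not\equiv0$. By unique continuation, $|Z|=(\int\chi Z^2)^{1/2}$ is a norm on $\cK_i=\cK(V_{\theta_i})$. Given a function $\phi$ and elements $Z_i\in\cK_i$, write
$$
\tilde\phi_i(y)=\sigma_i\delta_i^a\phi(\xi_i+\delta_iy),\qquad Y=\sum_i\sigma_i\delta_i^{-2}(\chi Z_i)_{\delta_i,\xi_i}.
$$
Let $\mathcal X$ be the space of $\phi\in C(\overline\Omega_k)$ such that $\int\chi\tilde\phi_iZ=0$ for all $i$ and all $Z\in\cK_i$.

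\begin{lemma}\label{inv}
For large $k$ and every $\psi\in C(\overline\Omega_k)$, the equation $\phi-G[f'(W)\phi+Y]=\psi$ has a unique solution $\phi\in\mathcal X$, $Z_i\in\cK_i$. It satisfies
$$
\|\phi\|_*+\e^{1-2a}\max_i|Z_i|\le C\|\psi\|_* .
$$
\end{lemma}

\begin{proof}
The operator is Fredholm of index zero, so it is enough to prove the estimate. Suppose that along a sequence $k\to\infty$ its left side equals $1$ while $\|\psi\|_*\to0$. Then $|f'(W)\phi|+|Y|\le C\cM$, and Lemma \ref{conv} gives $|\phi|\le(C\varpi+o(1))\omega$. Where $d\ge R\e$ we have $\varpi\le\e+1/R$. So for a fixed large $R$ there is an index $i$ with
$$
\sup_{B(\xi_i,R\e)}|\phi|/\omega+\e^{1-2a}|Z_i|\ge\tfrac14 .
$$
Apply elliptic estimates to $\phi-\psi$. A subsequence of $\e^{1-2a}(\tilde\phi_i,Z_i)$ converges locally uniformly to a pair $(\Phi,Z)\ne(0,0)$. Here $V=\lim V_{\theta_i}$, $Z\in\cK(V)$, and
$$
-\Delta\Phi-f'(V)\Phi=\chi Z,\qquad |\Phi|\le C(1+|y|)^{-1}.
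$$
Since $f'(V)=O(|y|^{-4})$, iterating the representation of $\Phi$ as a Newtonian potential gives $\Phi=O(|y|^{2-N})$ and $\Phi\in D^{1,2}$. Testing with $Z$ gives $Z=0$. Then $\Phi\in\cK(V)$, and the orthogonality conditions give $\Phi=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{red}
For large $k$ and each configuration there are $u\in W+\mathcal X$ and $Z_i\in\cK_i$, which depend in a $C^1$ way on the configuration, such that
$$
-\Delta u-\mu u-f(u)=Y\ \text{ in }\Omega_k,\qquad u=0\ \text{ on }\partial\Omega_k .
$$
They satisfy $\|u-W\|_*\le C\e$ and $|Z_i|\le C\e^{2a}$. In particular
\begin{equation}\label{est}
|u|\le C\cW\ \text{ in }\Omega_k,\qquad |u-\sigma_iV_i|\le C\e^a\ \text{ in }B_i .
\end{equation}
\end{proposition}

\begin{proof}
For $u=W+\phi$, the problem is the equation of Lemma \ref{inv} with
$$
\psi=G[f(W)]-W+G[f(W+\phi)-f(W)-f'(W)\phi].
$$
Put $\alpha=\min(1,p-1)$. If $\|\phi\|_*\le1$, then $|f'(W+\phi)-f'(W)|\le C\|\phi\|_*^\alpha\cW^{p-1}$. By \eqref{wts}, \eqref{err} and the two lemmas, we obtain a contraction on a ball of $\mathcal X$ of small fixed radius, and the stated bounds.

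The $C^1$ dependence follows from the implicit function theorem, applied to $u=G[f(u)+Y]$ together with the constraints
\begin{equation}\label{orth}
\int\chi(\tilde u_i-V_{\theta_i})Z=0\qquad\text{for all }Z\in\cK_i .
\end{equation}
The derivative of this system in $(u,Z_1,\dots,Z_k)$ is a small perturbation of the operator of Lemma \ref{inv}.
\end{proof}

We next describe $u$ at unit distance from the centres. Reflect the points $\xi_i$, keeping their data $q_i$ and $\eta_i$, in the tangent hyperplanes of $\partial\Omega_k$ at $kA$ and $kB$. This gives a finite chain indexed by $1-k\le i\le2k$. Define $g_i$ and $T_i$ for it by \eqref{gT}.

Take any sequence of configurations with $k\to\infty$, and any indices $j=j_k\in[0,k]$. Translate by $-\xi_j$ and shift the indices by an even integer close to $j$. A subsequence then converges to an infinite chain, which we call a \emph{local limit}. The quantities $g_i$ and $T_i$ converge as well. If $\min(j,k-j)\to\infty$, the domains converge to $\R^N$. Otherwise they converge to a half-space, and the limit chain is symmetric about its boundary. In both cases
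\begin{equation}\label{loc}
\e^{-a}u\to h\quad\text{in $C^1_{\rm loc}$ of the limit domain minus the poles.}
\end{equation}
Indeed $\e^{-a}f(V_i)$ converges to a point mass $C_Nq_i$. Hence $\e^{-a}G[f(V_i)]$ converges to $q_i\Gamma(\cdot-\xi_i)$, minus its mirror image in the case of a half-space. The sum over $i$ is dominated by $C\sum\Gamma(\cdot-\xi_i)$, and $\e^{-a}(u-W_0)\to0$ away from the poles. Elliptic estimates give the convergence of the gradients.

\subsection{The reduced problem}

Let $F=J(u)/(C_N\e^{2a})$, regarded as a function of the variables $\xi_i,w_i,\theta_i$.

\begin{proposition}\label{grad}
For large $k$, every critical point of $F$ gives a solution of \eqref{resc}. Moreover
\begin{equation}\label{gw}
\partial_{w_i}F=g_i+o(1),\qquad \nabla_{\theta_i}F=-aSq_i^{2/a}\nabla\hat\eta(\theta_i)+o(1),
\end{equation}
and there are vectors $\cT_0,\dots,\cT_k$ such that
\begin{equation}\label{gxi}
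\nabla_{\xi_i}F=\cT_{i-1}-\cT_i,\qquad \cT_i=T_i+o(1).
\end{equation}
All the errors are uniform in $i$.
\end{proposition}

\begin{proof}
\emph{Step 1: a formula for the derivative.} Along a variation of the parameters, the derivative of $J(u)$ is $\int Y\dot u$. Differentiate \eqref{orth}, with $Z$ a $C^1$ section of $\cK_i$ through $Z_i$. Since $\tilde u_i-V_{\theta_i}=O(\e^{2a})$ on the unit ball, we obtain
\begin{equation}\label{dF}
C_N\e^{2a}\dot F=\sum_i\bigg\{\int\chi Z_i\Big(\dot V_{\theta_i}-\frac{\dot\delta_i}{\delta_i}(a\tilde u_i+y\cdot\nabla\tilde u_i)-\frac{\dot\xi_i}{\delta_i}\cdot\nabla\tilde u_i\Big)+O\big(\e^{2a}|Z_i||\dot\theta_i|\big)\bigg\}.
\end{equation}
Suppose that only the $i$-th parameters vary, with $(\dot\theta_i,\dot\delta_i/\delta_i,\dot\xi_i/\delta_i)$ bounded. After an integration by parts we may replace $\tilde u_i$ by $V_{\theta_i}$. The right side becomes $\int\chi Z_iZ+O(\e^{2a}|Z_i|)$, where $Z\in\cK_i$ is defined by $\dot V_i=Z_{\delta_i,\xi_i}$. By Proposition \ref{block}(ii) and the nondegeneracy of $U$, every $Z\in\cK_i$ arises in this way. So at a critical point all the $Z_i$ vanish.

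\emph{Step 2: proof of \eqref{gw}.} Vary $w_i$ or $\theta_i$ at unit speed, and put $\psi=\sigma_iu-V_i$. Testing the equation with $\dot V_i$ on $B_i$ gives
$$
\int\chi Z_iZ=\int_{\partial B_i}(\psi\,\partial_\n\dot V_i-\dot V_i\,\partial_\n\psi)-\mu\int_{B_i}(V_i+\psi)\dot V_i-\int_{B_i}\big(f(V_i+\psi)-f(V_i)-f'(V_i)\psi\big)\dot V_i .
$$
We have $|\psi|\le C\e^a$ and $|\dot V_i|\le C\cW$. The last integral is therefore at most $C\e^{a(1+\alpha)}\int_{B_i}\cW^{p-\alpha}=O(\e^{2a+2})$. By \eqref{eps} and \eqref{Vi}, the term containing $\mu$ is
$$
-C_N\e^{2a}\Big(aS\big[(1+\eta_i)q_i^{2/a}\big]^{\textstyle\cdot}+o(1)\Big).
$$
In any local limit, $\e^{-a}\dot V_i\to\dot q_i\Gamma(\cdot-\xi_i)$ on $\partial B_i$. By \eqref{loc}, $\e^{-a}\psi$ converges there to $\sigma_i\sum_{j\ne i}\sigma_jq_j\Gamma(\cdot-\xi_j)$, which is harmonic in $B_i$. So the boundary integral is $C_N\e^{2a}(\dot w_i\sum_jE_{ij}+o(1))$. This proves \eqref{gw}. The errors are uniform because the sequence of configurations and indices was arbitrary.

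\emph{Step 3: proof of \eqref{gxi}.} The tensor
$$
\cS=\nabla u\otimes\nabla u-\Big(\frac12|\nabla u|^2-\frac\mu2u^2-\frac{|u|^{p+1}}{p+1}\Big)\mathrm{Id}
$$
has divergence $-Y\nabla u$. For translations, \eqref{dF} has no error term, and it reads
\begin{equation}\label{exact}
C_N\e^{2a}\nabla_{\xi_i}F=-\int_{B_i}Y\nabla u=\int_{\partial B_i}\cS\,\n .
\end{equation}
By \eqref{loc} and \eqref{flux0},
\begin{equation}\label{force}
\nabla_{\xi_i}F=T_{i-1}-T_i+o(1).
\end{equation}
Let $j_0=(k+1)/2$. Define the $\cT_j$ by $\cT_{j_0}=T_{j_0}$ and the first formula in \eqref{gxi}.

Consider the smaller cone $\{|y|\le\beta s^*\}$ inside \eqref{cone}, and let $D_j$ be its section by $\Pi_j$. In the part of this cone where $d\ge\frac14$ and $s^*\geq1$, we have $d^2(\mu+|u|^{p-1})\le C$. Interior gradient estimates and \eqref{est} then give $|\cS|\le C\e^{2a}d^{4-2N}$ there.

Suppose that $\min(j,k-j)\to\infty$. On the lateral surface of the cone $d\ge cs^*$. So the flux of $\cS$ through the part of this surface between $D_j$ and $D_{j_0}$ is $o(\e^{2a})$. By dominated convergence and \eqref{flux0},
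$$
\int_{D_j}\cS\,e=-C_N\e^{2a}(T_j+o(1)),
$$
and the same holds for $j_0$. The divergence theorem and \eqref{exact} now yield $\cT_j=T_j+o(1)$.

Finally choose $n_k\to\infty$ so slowly that $n_k$ times the uniform error in \eqref{force} tends to zero. Summing \eqref{force} extends the estimate to the indices with $\min(j,k-j)\le n_k$.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{s5}

\subsection{Existence of a critical point}

Extend the parameters to $2k$-periodic sequences by
$$
w_{1-i}=w_i,\qquad l_{-i}=l_i,\qquad t_{-i}=-t_i .
$$
By \eqref{base}, consecutive points of the reflected chain differ by $(1+l_i)e+t_i+O(\eta)$.

Let $\mathcal P_k$ be the space of the extended pairs $z=(w,l)$; recall that $l$ has mean zero. Its scalar product is half the sum over a period. Let $\cH_k$ be the symmetric operator on $\mathcal P_k$ obtained by applying $\cH$ and subtracting the mean of the second component. It acts as $\hat\cH$ on the nonzero frequencies, and as $\hat\cH_{11}(0)$ on constant $w$. By Lemma \ref{lin} it is invertible. Let $P_\pm$ be its positive and negative spectral projections.

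The matrices $|\hat\cH|^{-1}$ and $\hat\cH|\hat\cH|^{-1}$ are $C^1$ functions of the frequency, so their Fourier series converge absolutely. The change at frequency zero only adds an averaging operator. Hence
\begin{equation}\label{unif}
P_\pm\text{ and }|\cH_k|^{-1}\text{ are bounded on }\ell^\infty\text{ by a constant depending only on }N.
\end{equation}

For fixed $(A,B)$, $w$ and $\theta$, summation by parts in \eqref{gxi} gives
$$
\dot F=\tfrac12\cT_0\cdot\dot b_0+\sum_{i=1}^{k-1}\cT_i\cdot\dot b_i+\tfrac12\cT_k\cdot\dot b_k .
$$
So $\nabla_lF$ and $\nabla_tF$ are the components of $(\cT_i)$ parallel and orthogonal to $e$, minus their means.

Put $r=M_0\eta$ and consider the compact set
$$
\cB=\big\{(A,B)\in\cA,\quad \theta_i\in\Theta,\quad \|P_+z\|_\infty\le r,\quad \|P_-z\|_\infty\le r,\quad \|t\|_\infty\le r\big\}.
$$
Let $X$ be the continuous vector field which fixes $(A,B)$ and is given by
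$$
\dot z=-|\cH_k|^{-1}\nabla_zF,\qquad \dot t=-\nabla_tF,\qquad \dot\theta_i=-\nabla_{\theta_i}F .
$$
Lemma \ref{lin}, Proposition \ref{grad} and \eqref{unif} show that, on $\cB$,
$$
\|P_\pm\dot z\pm P_\pm z\|_\infty\le C_0(r^2+\eta)+o(1),\qquad \|\dot t-2at\|_\infty\le ar+C_0(r^2+\eta)+o(1),
$$
where $C_0\geq1$ depends only on $N$.

We now fix the parameters. Take $M_0=16C_0$. Then choose $\eta$ in Proposition \ref{block} so small that $2r<r_0$ and $C_0r\le\frac1{16}$. Local limits of configurations in $\cB$ are $M\eta$-regular with $M=M(N)$, and we also require that Lemma \ref{pos} applies. Finally let $k$ be large.

Then $X$ points strictly inwards on the faces $\|P_+z\|_\infty=r$. It points strictly outwards on the faces $\|P_-z\|_\infty=r$ and $|t_i|=r$. By \eqref{gw} and Proposition \ref{block}(iii), it points strictly outwards on the faces $\theta_i\in\partial\Theta$ as well. Moreover $dF(X)<0$, except on the compact set $\mathcal Z\subset\cB$ where all the derivatives of $F$ with $(A,B)$ fixed vanish.

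\begin{lemma}\label{hor}
At the points of $\mathcal Z$ there is $\tau\ge c>0$ such that, for variations with bounded $(\dot A,\dot B)$,
$$
k^{-1}\dot F=-\tau\,e\cdot(\dot B-\dot A)+o(1).
$$
\end{lemma}

\begin{proof}
On $\mathcal Z$ we have $\nabla_{\xi_i}F=0$ for $1<i<k$. So $\cT_1=\dots=\cT_{k-1}=:\mathbf T$, and $\mathbf T$ is close to $-2aSe$. By Lemma \ref{straight}, every local limit with $\min(j,k-j)\to\infty$ is parallel to the limit of $\mathbf T$. Hence the components of the $b_j$ orthogonal to $\mathbf T$ are $o(1)$, uniformly for $\sqrt k\le j\le k-\sqrt k$. The mean of the $b_j$ is $|A-B|e$. Therefore $\mathbf T=-\tau e+o(1)$ with $\tau=|\mathbf T|$.

By the mirror symmetry at the ends, $\cT_0$ and $\cT_k$ are normal to $\partial\Omega$ at $A$ and $B$ respectively, up to $o(1)$. On $\mathcal Z$ the value of $\dot F$ depends only on $(\dot A,\dot B)$, so we may keep $l_0$ and $l_k$ fixed. Then $\dot\xi_1=k\dot A+O(1)$ and $\dot\xi_k=k\dot B+O(1)$. The claim follows from
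$$
\dot F=(\cT_0-\mathbf T)\cdot\dot\xi_1+(\mathbf T-\cT_k)\cdot\dot\xi_k .\qedhere
$$
\end{proof}

\begin{proposition}\label{exist}
For all large odd $k$ and every choice of $I$, the function $F$ has a critical point in $\cB$.
\end{proposition}

\begin{proof}
Suppose that it has none. Lift tangent vectors of $\cA$ to $\cB$ by keeping $z,\theta$ fixed and setting $\dot t_i=-(t_i\cdot\dot e)e$. This preserves $|t_i|$ and the constraints on $t$. Let $\nabla'F$ be the gradient of $F$ along these lifts. By assumption it does not vanish on $\mathcal Z$.

Choose $\vartheta:\cA\to[0,1]$ equal to $1$ on $\partial\cA$, and supported in a fixed collar which contains no critical point of $|A-B|$. Let $X'$ be the lift of
$$
\vartheta\,\nabla|A-B|-(1-\vartheta)\nabla'F .
$$
By Lemma \ref{hor}, $dF(X')<0$ on $\mathcal Z$. So for small $s>0$ we have $dF(X+sX')<0$ on all of $\cB$. The field $X+sX'$ crosses the faces listed above in the same direction as $X$. Over $\partial\cA$ it points strictly inwards if the chords of $\mathcal D$ maximize the length, and strictly outwards if they minimize it. We replace it by a smooth approximation with the same properties.

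Let $\cB^-$ be the union of the closed faces where this field points outwards. Since $F$ decreases at a definite rate, every orbit leaves $\cB$, and it does so on first reaching $\cB^-$. The exit time is continuous by transversality. So $\cB^-$ is a strong deformation retract of $\cB$; this is Wa\.zewski's principle, see \cite{Co}.

On the other hand, the variables $P_+z$ and $P_-z$ range over convex bodies, and $t$ ranges over a disc bundle on $\cA$. With $\Z_2$ coefficients, the K\"unneth formula and the Thom isomorphism identify $H_*(\cB,\cB^-)$, up to a shift of degree, with
$$
H_*(\cA)\otimes H_*(\Theta,\partial\Theta)^{\otimes|I|}\qquad\text{or}\qquad H_*(\cA,\partial\cA)\otimes H_*(\Theta,\partial\Theta)^{\otimes|I|}
$$
in the two cases. Neither is zero, because a compact manifold has a fundamental class relative to its boundary. This is a contradiction.
\end{proof}

\subsection{The nodal domains}

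Let $u$ be the solution of \eqref{resc} given by Propositions \ref{grad} and \ref{exist}.

\begin{proposition}\label{count}
Put $m=1+\frac{k-1}2+|I|$. For large $k$, the number of nodal domains of $u$ lies in $[m,m+\iota]$.
\end{proposition}

\begin{proof}
\emph{Step 1: there are at least $m$ domains.} At a critical point all the $\cT_i$ coincide. So every local limit has $g_i=0$ and constant $T_i$, and it is straight by Lemma \ref{straight}. A limit taken at an end is also mirror symmetric, hence orthogonal to the boundary of the half-space.

By the choice of $I$, condition \eqref{pat} holds. Limits in $\R^N$ therefore fall under case (a) of Lemma \ref{pos}, and limits in a half-space fall under case (b). At the end $B$ one replaces $i$ by $k+1-i$, which preserves parity because $k$ is odd.

For even $i$, let $C_i$ be the solid cylinder of radius $R$ with axis $[\xi_{i-1},\xi_{i+1}]$. By \eqref{est}, $u>0$ on a ball of fixed radius about each $\xi_j$ with $j$ odd. Together with \eqref{loc} and Lemma \ref{pos}, this shows that for large $k$
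$$
C_i\subset\Omega_k\quad\text{and}\quad u>0\ \text{ on }\partial C_i\qquad\text{for all even }i.
$$
The union of the sets $\partial C_i$ is connected and contains all the odd centres. It lies in one positive nodal domain $\mathcal N_0$.

Let $i$ be even. By \eqref{est} and $c(V_{\theta_i})>0$, we have $u<0$ on $\partial B(\xi_i,R_1\e)$ for a fixed large $R_1$. The nodal domain $\mathcal N_i$ which contains this sphere lies inside $C_i$, and the spheres about the other even centres lie outside $C_i$. So the $\mathcal N_i$ are distinct.

If $i\in I$, then $u>0$ at a minimum point of $V_i$. The nodal domain $\mathcal N_i'$ of that point is enclosed by the same sphere. So the $\mathcal N_i'$ are distinct from each other and from $\mathcal N_0$. We have found $m$ nodal domains.

\emph{Step 2: there are at most $\iota$ others.} Fix $\tau>0$. By \eqref{est}, the set $\{|u|\ge\tau\e^{-a}\}$ lies within distance $C_\tau\e$ of the centres. Moreover $\tilde u_i-V_{\theta_i}\to0$ locally uniformly, $\Theta$ is compact, and each $V_\theta$ has connected positive and negative sets. So for large $k$ this set is covered by the $m$ domains of Step 1.

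Let $D$ be the union of the remaining nodal domains, and put $\mathcal V=1_D|u|^{p-1}$. By \eqref{wts}, for any $R_2$,
$$
\mathcal V\omega\le C(\e+R_2^{-1})\cM\quad\text{where }d\ge R_2\e,\qquad \mathcal V\omega\le C_{R_2}\tau^{p-1}\cM\quad\text{where }d\le R_2\e .
$$
Let $\tau'>0$. Choose $R_2$ large, then $\tau$ small, then $k$ large. Lemma \ref{conv} gives $\Gamma*(\mathcal V\omega)\le C_N\tau'\omega$. By Schur's test with the function $\mathcal V^{1/2}\omega$, the operator $\mathcal V^{1/2}(-\Delta)^{-1}\mathcal V^{1/2}$ has norm at most $\tau'$ on $L^2(\R^N)$. Equivalently, $\int\mathcal V\varphi^2\le\tau'\int|\nabla\varphi|^2$ for all $\varphi\in D^{1,2}$.

Testing \eqref{resc} on a nodal domain $\mathcal N\subset D$, we obtain
$$
(1-\tau')\int_{\mathcal N}|\nabla u|^2\le\mu\int_{\mathcal N}u^2 .
$$
If there were $\iota+1$ such domains, the min-max principle would give $(1-\tau')\lambda_{\iota+1}\le\lambda$. This is false for small $\tau'$.
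\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Given a large $m$, put $n=\lfloor\frac47(m-1)\rfloor$ and $k=2n+1$. Consider the admissible sets $I$ with $|I|=m-1-n$. Each contains the $\lceil n/2\rceil$ indices congruent to $2$ modulo $4$. Its other $n/4+O(1)$ elements are chosen freely among the $\lfloor n/2\rfloor$ multiples of $4$. So there are at least $c\,2^{2m/7}/\sqrt m$ such sets.

By Propositions \ref{exist} and \ref{count}, each of them gives a solution with between $m$ and $m+\iota$ nodal domains. By \eqref{est}, the scale invariant integral $\int|u|^{2^*}$ is comparable to $k$, hence to $m$.

A solution determines its centres up to $O(\e)$, and it determines which of them carry a sign-changing profile. So it determines $I$ up to the reversal $i\mapsto k+1-i$. At most two sets $I$ therefore give the same solution. Since $\frac27>\frac14$, the theorem follows.
\end{proof}

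\end{document}
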